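\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\newtheorem{exmp}{Example}[section]
\def\eps{\varepsilon}
\def\p{\partial}
\def\mR{{\mathbb R}}\def\mT{{\mathbb T}}\def\mZ{{\mathbb Z}}
\def\mE{{\mathbb E}}\def\mP{{\mathbb P}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}
\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}\def\cX{{\mathcal X}}\def\cZ{{\mathcal Z}}
\def\fa{{\mathfrak a}}\def\fb{{\mathfrak b}}\def\fc{{\mathfrak c}}
\def\hn{\widehat\nabla}
\def\dif{\,{\rm d}}
\DeclareMathOperator{\curl}{curl}
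\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Exponential mixing for Rayleigh--B\'enard convection]{Exponential mixing for Rayleigh--B\'enard convection with degenerate stochastic heating of one plate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two-dimensional Rayleigh--B\'enard convection between no-slip plates has a unique, exponentially mixing invariant measure when five Fourier modes of the temperature of the lower plate fluctuate randomly. No noise acts inside the fluid. The Rayleigh number, the Prandtl number, the aspect ratio and the strength of the noise are arbitrary. Three modes suffice, except possibly at one Prandtl number. The main step is a H\"ormander-type bracket computation carried out in the boundary layer of the heated plate.
\end{abstract}

\maketitle

\section{Introduction}

A layer of fluid heated from below is described by the Boussinesq equations
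\begin{equation}\label{RB}
\left\{
\begin{aligned}
&\p_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\theta e_2,\qquad \nabla\cdot u=0,\\
&\p_t\theta+u\cdot\nabla\theta=\Delta\theta .
\end{aligned}
\right.
\end{equation}
Here $(x,y)\in D=\mT\times(0,1)$, where $\mT=\mR/L\mZ$, and $\nu>0$ is the Prandtl number. The temperature is scaled so that its mean drop across the layer is $\nu\,{\rm Ra}$, where ${\rm Ra}$ is the Rayleigh number. Simulations show that several turbulent states, with different heat transport, can coexist at the same parameters \cite{WVLS}. One would like to know whether weak thermal fluctuations select a single statistical state.

On the torus, ergodicity of the randomly forced system was studied by Lee and Wu \cite{LW}. F\"oldes, Glatt-Holtz, Richards and Thomann \cite{FGRT} proved exponential mixing there with white noise on a few temperature modes, and \cite{HPWZ} treats jump noise. For a layer between heated no-slip plates, the closest result is that of F\"oldes, Glatt-Holtz, Richards and Whitehead \cite{FGRW}. With noise in the temperature alone, they obtain unique ergodicity if sufficiently many modes are forced in the bulk and the Prandtl number is large. To our knowledge, it has remained open whether a fixed finite number of thermal noises can make this system uniquely ergodic at all Rayleigh and Prandtl numbers.

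In this paper we answer this question, with a noise that acts only through the lower plate. Let $k_0=2\pi/L$, let $\cZ_0\subset k_0\mZ$ be finite and symmetric, and let $E$ be the space of real trigonometric polynomials with frequencies in $\cZ_0$. We impose
\begin{equation}\label{BC}
u|_{y=0,1}=0,\qquad \theta|_{y=1}=0,\qquad \theta|_{y=0}=z(t,x),
\end{equation}
where $z$ is the Ornstein--Uhlenbeck process
\begin{equation}\label{OU}
{\rm d}z=-\gamma(z-\bar z)\dif t+{\rm d}\xi .
\end{equation}
Here $\gamma>0$, $\bar z\in E$, and $\xi$ is a Brownian motion in $E$ with any non-degenerate covariance. The classical problem corresponds to the constant $\bar z=\nu\,{\rm Ra}$. Let $r_*$ be the real root of $r^3+r=4$, and put $\nu_*=r_*^{-2}\approx0.526$.

\begin{hypothesis}\label{hyp}
The set $\cZ_0$ contains $0$ and $\pm k_0$. If it contains nothing else, then $\nu\neq\nu_*$.
\end{hypothesis}

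\begin{thm}\label{thm0}
Under Hypothesis \ref{hyp}, the Markov process $(z,u,\theta)$ defined by \eqref{RB}--\eqref{OU} has exactly one invariant probability measure, and this measure is exponentially mixing.
\end{thm}

The precise statement is Theorem \ref{main}.

The hypoelliptic theory of stochastic fluid equations originates in \cite{MP,HM06,HM11}. We take our starting point from the work of Peng, Huang and Zheng \cite{PHZ} on the fractional MHD equations. There the noise acts on one component, passes to the other through the coupling, and returns to the first in new Fourier modes. Iterating these brackets makes the Malliavin matrix non-degenerate. A related chain of brackets appears earlier in \cite{FGRT}. Both computations use the periodic setting, where each bracket involves finitely many modes. In domains with boundary, Shirikyan \cite{Sh} proved mixing for the Navier--Stokes equations with a bounded, infinite-dimensional boundary noise. Liu, Xiang and Zhang \cite{LXZ} treated a localized interior force with slip conditions.

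For \eqref{RB}--\eqref{OU} the usual brackets cannot be formed, since a change of the plate temperature produces a source concentrated on the wall. Our main contribution is a substitute for them. A fluctuation of $z$ on the time scale $\eps^2$ creates a thermal layer of thickness $\eps$. Buoyancy turns it into a velocity layer, which advects a second thermal layer and so adds the two horizontal wave numbers. The roughness of the Brownian path allows us to isolate this interaction as $\eps\to0$. Its coefficient is non-zero whenever the two wave numbers have different lengths, a condition that also appears in \cite{PHZ}. By induction, an adjoint solution in the kernel of the Malliavin matrix has no heat flux through the plate. Interactions three and four orders higher in $\eps$ then show that its remaining Cauchy data vanish, and unique continuation finishes the argument.

The other ingredients are adaptations of known ideas. Pathwise roughness is used to separate terms in \cite{MP,FS}. Unique continuation for Stokes systems by Carleman estimates goes back to \cite{FL}. The passage from a dense range to a contracting coupling follows Kuksin, Nersesyan and Shirikyan \cite{KNS}, and the last step is the weak Harris argument of \cite{HMS}. We prove the versions that we need.

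Section 2 fixes the setting and states the main theorem. Section 3 contains the estimates on solutions and adjoint solutions. The brackets are computed in Section 4. In Section 5 we show that the Malliavin matrix is injective and construct the coupling. Section 6 proves Theorem \ref{main}.

\section{Preliminaries}

\subsection{Mathematical setting}
Let $L^2_\sigma$ be the space of divergence-free $L^2$ fields on $D$ that are tangent to the plates. Pressures are periodic in $x$. The phase space is
\[
\cX=E\times L^2_\sigma\times L^2(D),
\]
with its Hilbert norm $\|\cdot\|$. We write $X=(z,U)$ and $U=(u,\theta)$.

Let $\cW_T$ be the space of continuous paths $\xi:[0,T]\to E$ with $\xi(0)=0$, with the supremum norm $\|\xi\|_T$. It carries the law $\mP$ of the noise, whose Cameron--Martin space is denoted by $\cH$. For $\xi\in\cW_T$, solve \eqref{OU}, and let $\theta^\flat$ be the bounded solution of the heat equation with zero initial data and the boundary values in \eqref{BC}. The pair $(u,\theta-\theta^\flat)$ has zero boundary values. It satisfies \eqref{RB} with the extra terms $\theta^\flat e_2$ and $\nabla\cdot(u\theta^\flat)$. The usual two-dimensional energy method \cite{Te} gives a unique solution in $C_tL^2\cap L^2_tH^1_0$, with time derivative in $L^2_tH^{-1}$. Denote the resulting state by $X_t=S_t(X_0,\xi)$.

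The equation is quadratic in this space, its linearization is uniquely solvable, and $z\mapsto\theta^\flat\in L^\infty$ is linear and bounded. By the implicit function theorem, $S_T:\cX\times\cW_T\to\cX$ is of class $C^1$. Set
\[
J_T=D_XS_T,\qquad \cA_T=D_\xi S_T|_{\cH},\qquad \cM_T=\cA_T\cA_T^* .
\]
The operator $\cM_T$ is the Malliavin matrix. It is injective exactly when $\cA_T$ has dense range.

The adjoint of the linearized system is the following backward problem for $\Xi=(\varphi,\chi)$:
\begin{equation}\label{adj}
\left\{
\begin{aligned}
&-\p_t\varphi-\nu\Delta\varphi+\nabla q=F:=(\nabla\varphi+\nabla\varphi^{\mathsf T})u-\chi\nabla\theta,\qquad\nabla\cdot\varphi=0,\\
&-\p_t\chi-\Delta\chi=u\cdot\nabla\chi+\varphi_2,\qquad \Xi|_{y=0,1}=0,
\end{aligned}
\right.
\end{equation}
with $\Xi(T)\in L^2_\sigma\times L^2$. Its Cauchy data on the lower plate are
\[
\fa=\p_y\chi|_{y=0},\qquad \fb=\p_y\varphi_1|_{y=0},\qquad \fc=\p_y^2\varphi_1|_{y=0}.
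\]
Section 3 shows that these traces exist almost surely. Let $h\in C_c^\infty((0,T);E)$. Shifting $\xi$ by $h+\gamma\int_0^\cdot h$ changes $z$ by $h$. By Green's formula, the corresponding variation $\delta U$ satisfies
\begin{equation}\label{dual}
\langle\Xi(T),\delta U(T)\rangle=\int_0^T\!\!\int_\mT \fa\,h\dif x\dif t .
\end{equation}

We use $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\p_y,\p_x)$ and $\curl v=\p_xv_2-\p_yv_1$. Put $d=y(1-y)$ and
\[
\hat u=(u_1,u_2/d),\qquad \hn=(\p_x,d\,\p_y),\qquad\text{so that}\quad u\cdot\nabla f=\hat u\cdot\hn f .
\]

\subsection{Main theorem}
Let $P_t$ be the Markov semigroup of $X_t$. For $\Phi:\cX\to\mR$ and $m\ge0$, define
\[
[\Phi]_m=\sup_{X\neq X'}\frac{|\Phi(X)-\Phi(X')|}{(1+\|X\|+\|X'\|)^m\|X-X'\|}.
\]

\begin{thm}\label{main}
Under Hypothesis \ref{hyp}, the semigroup $P_t$ has a unique invariant probability measure $\mu_*$. It has the following properties.
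\begin{itemize}
\item[(i)] (Mixing) For all $\eta>0$ and $m\geq0$ there are $C,\gamma_0>0$ such that
\[
\Big|P_t\Phi(X_0)-\int\Phi\dif\mu_*\Big|\le Ce^{-\gamma_0t+\eta\|X_0\|^2}[\Phi]_m
\]
for all $X_0\in\cX$, all $t\ge0$ and all $\Phi$ with $[\Phi]_m<\infty$.
\item[(ii)] (Law of large numbers) For such $\Phi$ and every $X_0\in\cX$,
\[
\frac1T\int_0^T\Phi(X_t)\dif t\longrightarrow\int\Phi\dif\mu_*\quad\text{in mean square as }T\to\infty .
\]
\end{itemize}
\end{thm}

\begin{Rem}
The constants depend on all the parameters, and the proof does not estimate them. We do not know whether three modes suffice at $\nu=\nu_*$, where the leading coefficient of the first bracket vanishes. The theorem makes no claim about the model of \cite{FGRW}, in which the plate temperatures are fixed and the noise is in the bulk.
\end{Rem}

\begin{exmp}
Let $\cZ_0=\{0,\pm k_0,\pm2k_0\}$ and $\bar z=\nu\,{\rm Ra}>0$. Then Hypothesis \ref{hyp} holds for all parameters. The observable $\Phi=1+(L\bar z)^{-1}\int_Du_2\theta$ has $[\Phi]_1<\infty$. Its time average, the Nusselt number, therefore exists and does not depend on the initial state.
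\end{exmp}

\section{Estimates on $X_t$, $J_T$ and $\Xi$}

\subsection{Energy estimates}

\begin{lemma}\label{energy}
\begin{enumerate}
\item There are $c,C>0$ such that, for all $t\ge0$,
\begin{gather}
\|U(t)\|\le Ce^{-ct}\|U(0)\|+C\sup_{s\le t}e^{-c(t-s)}|z(s)|,\label{e1}\\
\|X_t\|\le Ce^{-ct}\|X_0\|+C(1+\|\xi\|_t).\label{e2}
\end{gather}
\item For $T>0$, the operator $J_T$ is compact and $\|J_T\|\le\exp\big(C_T(1+\|X_0\|^2+\|\xi\|_T^2)\big)$.
\item If $B\subset\cX$ is bounded and $\Gamma\subset\cW_T$ is compact, then $S_T(B\times\Gamma)$ is relatively compact.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Starting from a time $s$, split $\theta=\theta^a+\theta^b$ into two solutions of the advection-diffusion equation. Here $\theta^a$ has zero boundary values and $\theta^b(s)=0$. Then $\frac{\rm d}{{\rm d}t}\|\theta^a\|^2=-2\|\nabla\theta^a\|^2$, and the maximum principle gives $\|\theta^b(t)\|_\infty\le C\sup_{[s,t]}|z|$. Iterating over unit time intervals bounds $\theta$. The inequality $\frac{\rm d}{{\rm d}t}\|u\|\le-\nu\pi^2\|u\|+\|\theta\|$ then gives \eqref{e1}. Solving \eqref{OU} gives \eqref{e2}.

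(2) Write the variation as $(\delta z,w,\vartheta+(1-y)\delta z)$, where $\delta z=e^{-\gamma t}\delta z_0$. Put $Y=\|w\|^2+\|\vartheta\|^2+|\delta z_0|^2$, and use the splitting with $s=0$. We estimate the terms containing $\nabla u$ and $\nabla\theta^a$ by Ladyzhenskaya's inequality, and integrate by parts in the term containing $\nabla\theta^b$. This gives
\[
Y'\le C\big(1+\|\nabla u\|^2+\|\nabla\theta^a\|^2+\|\theta^b\|_\infty^2\big)Y .
\]
By the energy identities, the integral of the bracket is at most $C_T(1+\|X_0\|^2+\|\xi\|_T^2)$.

By the Aubin--Lions lemma, a sequence of variations with bounded initial data has a subsequence that converges strongly at some time in $(0,T)$. By continuous dependence it converges at time $T$. So $J_T$ is compact. The same argument for the nonlinear equation proves (3).
\end{proof}

For the rest of this section and in Section 4, we fix an initial state, a path $\xi$ that is H\"older continuous of every order less than $1/2$, and a solution $\Xi$ of \eqref{adj}. We also fix an open interval $I\Subset(0,T)$. Constants may depend on all of these. For a function of $(t,x,y)$, the statement $f=O(y^m)$ refers to $f$ \emph{and each of its $x$-derivatives}, locally uniformly in $t\in I$.

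\begin{lemma}\label{basic}
The functions $\nabla u$, $\nabla(\theta-\theta^\flat)$, $\nabla\varphi$ and $\nabla\chi$ are $O(1)$. Consequently $\hat u$, $\hat\varphi$, $\hn u$, $\hn\varphi$ and $\hn\chi$ are $O(d)$.
\end{lemma}

\begin{proof}
All bounds in this proof are local in $t\in(0,T)$. The function $\theta^\flat$ is a trigonometric polynomial in $x$. The heat kernel and the H\"older continuity of $z$ give $|\p_y\theta^\flat|\le C_\delta y^{-\delta}$ for each $\delta>0$. In particular $\nabla\theta^\flat\in L^\infty_tL^2$. The usual $H^1$ estimate then puts $W=(u,\theta-\theta^\flat)$ and $\Xi$ in $L^\infty_tH^1\cap L^2_tH^2$.

Derivatives in $x$ preserve the boundary conditions. The function $\p_x^iW$ solves the linearized system. By induction on $i$, it belongs to $L^2_tH^1$ and its source belongs to $L^2_tL^2$. The same estimate, applied to difference quotients, gives $\p^i_xW\in L^\infty_tH^1\cap L^2_tH^2$. This also applies to $\Xi$.

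It follows that $W$ and $\Xi$ are $O(1)$. Hence all $x$-derivatives of the right-hand sides of their equations lie in $L^\infty_tL^2$. The smoothing of the heat and Stokes semigroups puts all $x$-derivatives of $W$ and $\Xi$ in $L^\infty_tH^{7/4}$. Since $H^{7/4}(0,1)\subset C^1[0,1]$, the first assertion follows. The second follows from the boundary conditions and $\p_yu_2=-\p_xu_1$, with the same identity for $\varphi$.
\end{proof}

\subsection{Frequency localization in time}
From now on $\eps\in\{1,\frac12,\frac14,\dots\}$ and $\rho=\eps+y$. Let $\sum_\eps\Pi_\eps=1$ be a Littlewood--Paley decomposition in time. The symbol of $\Pi_\eps$ is supported in $\frac14\le\eps^2|\lambda|\le4$, or in $|\lambda|\le4$ if $\eps=1$. For a weight $w=w_\eps(y)$, we write $f\prec w$ if
\[
|\Pi_\eps\p_x^i(\eta f)(t,x,y)|\le C_{\eta,i,\delta}\,\eps^{-\delta}w_\eps(y)
\]
for all $\eta\in C_c^\infty(I)$, $i\ge0$ and $\delta>0$. We write $f\prec_2w$ if $\p_y^jf\prec\eps^{-j}w$ for $j=0,1,2$. By Bernstein's inequality,
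\begin{equation}\label{bern}
f\prec\eps^\beta,\quad\beta>2k\quad\Longrightarrow\quad\p_t^kf=O(1).
\end{equation}

We shall use the following product rule. Let $w$ and $w'$ be sums of weights $\eps^\beta\rho^{-l}$ with $\beta>\max(l,0)$, and let $f=O(y^m)$ and $g=O(y^{m'})$. Then
\begin{equation}\label{prod}
f\prec w,\quad g\prec w'\quad\Longrightarrow\quad fg\prec y^{m'}w+y^mw' .
\end{equation}
To see this, cut off in time and write
\[
fg=\sum_{\eps'}\Big(\Pi_{\eps'}f\sum_{\eps''\ge\eps'}\Pi_{\eps''}g+\Pi_{\eps'}g\sum_{\eps''>\eps'}\Pi_{\eps''}f\Big).
\]
The inner sums are $O(y^{m'})$ and $O(y^m)$. Only the terms with $\eps'\le C\eps$ survive the application of $\Pi_\eps$, and their bounds sum geometrically.

Let $\Lambda_\eps$ be the complex $c_0\eps^{-2}$-neighbourhood of the support of the symbol of $\Pi_\eps$, with $c_0$ small. Suppose that an operator-valued function is holomorphic on $\Lambda_\eps$ and bounded there by $B$. After a smooth cut-off on the scale $\eps^{-2}$, Cauchy's estimates bound its inverse Fourier transform by
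\begin{equation}\label{kernel}
C_NB\,\eps^{-2}(1+|t|/\eps^2)^{-N}\qquad\text{for every }N .
\end{equation}

\begin{lemma}\label{linear}
Let $f=O(1)$ vanish on the plates.
\begin{enumerate}
\item Let $w$ be a sum of weights $\eps^\beta\rho^{-l}$. If $\pm\p_tf-\Delta f=G$ and $f,G\prec w$, then $f\prec_2\eps^2w$.
\item Let $\pm\p_tf-\nu\Delta f+\nabla q=G$ and $\nabla\cdot f=0$. Suppose that $f,G_1\prec\eps^\beta$ and $G_2\prec w$, where $\int_0^1w\dif y\lesssim\eps^\beta\log(2/\eps)$. Then $f\prec_2\eps^{\beta+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by $\eta$ adds $\pm\eta'f$ to the source, which is allowed. Take Fourier transforms in $t$ and $x$. By \eqref{kernel}, it suffices to prove resolvent estimates for $s=\pm i\lambda$, $\lambda\in\Lambda_\eps$, at each horizontal frequency $n$. We may lose a power of $1+|n|$, and in this proof $\lesssim$ allows such a loss.

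The Dirichlet Green function $g$ of $s+\nu n^2-\nu\p_y^2$ satisfies
\begin{equation}\label{green}
|\p_y^jg(y,y')|\lesssim\eps^{1-j}e^{-c|y-y'|/\eps},\qquad j=0,1 .
\end{equation}
The same holds with $1$ in place of $\nu$. Moreover $w(y')\le C(1+|y-y'|/\eps)^Cw(y)$. This proves (1), the second derivative being read from the equation.

For (2), if $n=0$ then $f_2=0$ and $f_1$ solves a heat equation. Let $n\ne0$, and put $M=\|G_1\|_{L^\infty_y}+\|G_2\|_{L^1_y}$. Since $f_2'=-inf_1$, we have $|\langle G,f\rangle|\lesssim M\|f\|_{L^2}$. The energy estimate gives $\eps^{-2}\|f\|_{L^2}+\|f'\|_{L^2}\lesssim M$. The two equations read
\[
q'=G_2-(s+\nu n^2)f_2-in\nu f_1',\qquad inq=G_1-(s+\nu n^2)f_1+\nu f_1'' .
\]
The first bounds $\|q'\|_{L^1}$. The second bounds the integral of $q$ against a fixed bump function. Hence $\|q\|_\infty\lesssim M$. Now apply \eqref{green} to $f_1$, whose source is $G_1-inq$, and recover $f_2$ by integration.
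\end{proof}

Let $V_{n,\lambda}=(v,\Theta)$ be the linear response to the plate temperature $e^{i\lambda t+inx}$. That is,
\[
i\lambda\Theta=\Delta\Theta,\qquad i\lambda v-\nu\Delta v+\nabla q=\Theta e_2,\qquad\nabla\cdot v=0,
\]
with $\Theta|_{y=0}=e^{inx}$ and all other boundary values zero. For $n=0$ we have $v=0$. In general, write $v=\nabla^\perp\Psi$ with $\Psi|_{y=0,1}=0$, and put $\Omega=\curl v$. The boundary layer is described by
\begin{equation}\label{prof}
\begin{gathered}
r=\nu^{-1/2},\qquad\mu=e^{i\pi/4},\qquad G(y)=e^{-\mu y},\\
H'(y)=\mu\,\frac{e^{-\mu y}-e^{-r\mu y}}{1-\nu},\qquad H(0)=0 .
\end{gathered}
\end{equation}
At $\nu=1$, this formula and those derived from it are understood by continuity.

\begin{lemma}\label{resp}
Fix $n$. For $\lambda\in\Lambda_\eps$,
\begin{equation}\label{Vb}
\begin{gathered}
|\Theta|+y|\p_y\Theta|\lesssim e^{-cy/\eps},\qquad |\hat v|+|\hn v|\lesssim\eps^4\rho^{-1},\\
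|\Omega|\lesssim\eps^2e^{-cy/\eps}+\eps^3e^{-c(1-y)/\eps}.
\end{gathered}
\end{equation}
For $\lambda=\eps^{-2}$, as $\eps\to0$,
\[
\Theta(x,\eps y)\to e^{inx}G(y),\qquad\eps^{-4}\Psi(x,\eps y)\to in\,e^{inx}H(y),
\]
locally uniformly with all derivatives. For $\lambda=-\eps^{-2}$ the same holds with $\bar G$ and $\bar H$. In these limits $\eps$ need not be dyadic.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small, and we drop the factor $e^{inx}$. We have $\Theta=\sinh(\kappa(1-y))/\sinh\kappa$ with $\kappa^2=i\lambda+n^2$. This proves the claims about $\Theta$.

Let $n\ne0$ and $\sigma=(i\lambda/\nu+n^2)^{1/2}$, with $\re\sigma>0$. Since $\nu(\sigma^2-\p_y^2)\Omega=in\Theta$,
\[
\Omega=\Omega_D+A_0e^{-\sigma y}+A_1e^{-\sigma(1-y)} .
\]
The Dirichlet solution satisfies $|\Omega_D|\lesssim\eps^2e^{-cy/\eps}$ by \eqref{green}. The no-slip conditions say that $\Omega$ is orthogonal to $\sinh(n(1-y))$ and to $\sinh(ny)$. Thus
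\begin{align*}
(\sigma^{-1}\sinh n+O(\eps^2))A_0+O(\eps^2)A_1&=O(\eps^3),\\
O(\eps^2)A_0+(\sigma^{-1}\sinh n+O(\eps^2))A_1&=O(\eps^4).
\end{align*}
Hence $A_0=O(\eps^2)$ and $A_1=O(\eps^3)$, which is the bound on $\Omega$. Integrating $\Psi''-n^2\Psi=\Omega$ from $y=1$ gives $|\Psi'|\lesssim\eps^3e^{-cy/\eps}+\eps^4$. Together with $\Psi(0)=\Psi(1)=0$, this yields \eqref{Vb}.

The rescaled stream functions and their first two derivatives are bounded. By the differential equation, they are precompact with all derivatives. Each limit is a bounded solution of
\[
(i-\nu\p_y^2)\Psi''=inG,\qquad\Psi(0)=\Psi'(0)=0 .
\]
The only such solution is $inH$.
\end{proof}

Let $z^\sharp$ be the product of $z$ with a function in $C_c^\infty(0,T)$ that equals $1$ on $I$. Write $z^\sharp=\sum_{k\in\cZ_0}z_k^\sharp(t)e^{ikx}$. Define $U^0=(u^0,\theta^0)$ on $\mR\times D$ by applying the Fourier multiplier $V_{k,\lambda}$ to $z^\sharp_k$ and summing over $k$. We have $|\Pi_\eps z^\sharp|\lesssim\eps^{1-\delta}$. By \eqref{kernel},
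\begin{equation}\label{U0}
\Pi_\eps U^0\text{ satisfies the bounds \eqref{Vb} multiplied by }C_\delta\eps^{1-\delta},\text{ uniformly in }t\in\mR .
\end{equation}
Put $U^1=(u^1,\theta^1)=U-U^0$ on $I$.

\begin{proposition}\label{state}
We have $u^1\prec_2\eps^7$ and $\theta^1\prec_2\eps^7\rho^{-3}$. Consequently
\begin{equation}\label{Ub}
\hat u\prec\eps^5\rho^{-1},\qquad\nabla u\prec\eps^3,\qquad\theta,\ y\p_y\theta\prec\eps^5\rho^{-4}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{U0}, the bounds \eqref{Ub} hold for $U^0$, and $\hn u^0\prec\eps^5\rho^{-1}$. On $I$, the difference $\theta^0-\theta^\flat$ solves the heat equation with zero boundary values, so it is smooth. Hence $\nabla U^1$ and $\hn\theta$ are $O(1)$. The function $U^1$ vanishes on the plates and solves
\[
\p_t\theta^1-\Delta\theta^1=-\hat u\cdot\hn\theta,\qquad
\p_tu^1-\nu\Delta u^1+\nabla p^1=-\hat u\cdot\hn u+\theta^1e_2 .
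\]
The sources are $O(1)$. So Lemma \ref{linear} gives the case $\sigma=2$ of
\[
u^1\prec_2\eps^\sigma,\qquad\theta^1\prec_2\eps^7\rho^{-3}+\eps^\sigma .
\]
Assume this for some $2\le\sigma\le6$. Incompressibility gives $\hat u^1\prec\eps^\sigma$. Since $\hat u$ and $\hn u$ are $O(y)$, the rule \eqref{prod} gives
\[
\hat u\cdot\hn u\prec\eps^5+\eps^{\sigma-1},\qquad\hat u\cdot\hn\theta\prec\eps^5\rho^{-3}+\eps^{\sigma-1}.
\]
Also $\int_0^1\eps^7\rho^{-3}\dif y\lesssim\eps^5$. Lemma \ref{linear} now gives the assertion with $\sigma+1$ in place of $\sigma$. We continue until $\sigma=7$.
\end{proof}

The adjoint solution becomes more regular when its heat flux vanishes.

\begin{proposition}\label{adjreg}
We have $\varphi\prec_2\eps^4$ and $\chi\prec_2\eps^6$. Moreover $\chi=\fa y+O(y^2)$ and $\p_t\fa=O(1)$.

If $\fa=0$ on $I\times\mT$, then
\[
\varphi,\chi\prec_2\eps^7,\qquad\chi\prec\eps^7\rho^2,\qquad\hn\chi=O(y^4).
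\]
In this case $\p_y^3\varphi$, $\p_t\fb$ and $\p_t\fc$ are $O(1)$, and
\begin{equation}\label{taylor}
\begin{aligned}
\varphi_1&=\fb y+\tfrac12\fc y^2+O(y^3),\\
\varphi_2&=-\tfrac12\p_x\fb\,y^2-\tfrac16\p_x\fc\,y^3+O(y^4),\\
\chi&=\tfrac1{24}\p_x\fb\,y^4+\tfrac1{120}\p_x\fc\,y^5+O(y^6).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We first show that, for $m\in\{1,2,4\}$,
\begin{equation}\label{claim}
\chi=O(y^m)\quad\Longrightarrow\quad\varphi\prec_2\eps^{m+3},\qquad\chi\prec_2\eps^{\min(7,m+5)} .
\end{equation}
The sources in \eqref{adj} are $O(1)$, because $\chi\p_y\theta=(\chi/y)(y\p_y\theta)$. Thus $\Xi\prec_2\eps^2$.

Suppose that $\chi\prec_2\eps^\sigma$ with $\sigma\ge2$. Then $\chi/y\prec\eps^\sigma\rho^{-1}$. From \eqref{prod}, \eqref{Ub} and Lemma \ref{basic} we obtain
\[
u\cdot\nabla\chi\prec\eps^5+\eps^{\sigma-1},\qquad
\chi\p_x\theta\prec\eps^{m+1}+\eps^\sigma,\qquad
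\chi\p_y\theta\prec\rho^{-1}(\eps^{m+1}+\eps^\sigma).
\]
If also $\varphi\prec_2\eps^\sigma$, then
\[
u\cdot\nabla\varphi,\ u\cdot\p_x\varphi\prec\eps^5+\eps^{\sigma-1},\qquad u\cdot\p_y\varphi\prec\eps^5\rho^{-1}+\eps^{\sigma-1}.
\]
The two terms with the factor $\rho^{-1}$ occur only in $F_2$. So Lemma \ref{linear} raises $\sigma$ by one until $\sigma=m+3$. Repeating the argument for the equation of $\chi$ alone completes the proof of \eqref{claim}. The case $m=1$, together with \eqref{bern}, gives the first part of the proposition.

Now let $\fa=0$. Then $\chi=O(y^2)$, so $\chi\prec_2\eps^7$ by \eqref{claim}. By \eqref{bern}, $\p_t^k\p_y^2\chi=O(1)$ for $k\le2$. Hence $\p_t^k\chi=O(y^2)$ and $\p_t^k\p_y\chi=O(y)$ for $k\le2$. In the same way, $\p_tu=O(y)$ and $\p_t\varphi_2=O(y^2)$. Therefore
\[
\p_y^2\chi=-\varphi_2-\p_t\chi-\p_x^2\chi-u\cdot\nabla\chi
\]
and its time derivative are $O(y^2)$. Integrating from $y=0$, we find that $\chi$, $\p_t\chi$ and $\hn\chi$ are $O(y^4)$. The same equation then gives
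\begin{equation}\label{chiyy}
\p_y^2\chi=-\varphi_2+O(y^4).
\end{equation}
By \eqref{claim} with $m=4$, we have $\varphi\prec_2\eps^7$. The rule \eqref{prod} now gives
\[
u\cdot\nabla\chi+\varphi_2\prec y^4\eps^5\rho^{-1}+y\,\eps^6\rho+\eps^7\lesssim\eps^5\rho^2 ,
\]
so $\chi\prec\eps^7\rho^2$ by Lemma \ref{linear}.

Finally, $\zeta=\curl\varphi$ satisfies
\begin{equation}\label{zeta}
-\p_t\zeta-\nu\Delta\zeta=u\cdot\nabla\zeta+Q(\nabla u,\nabla\varphi)-\p_x\chi\,\p_y\theta+\p_y\chi\,\p_x\theta ,
\end{equation}
where $Q$ is a constant bilinear form. The right-hand side and $\p_t\zeta$ are $O(1)$. Hence $\p_y^2\zeta$ and $\p_y^3\varphi$ are $O(1)$. Taylor's formula, incompressibility and \eqref{chiyy} give \eqref{taylor}. The bounds on $\p_t\fb$ and $\p_t\fc$ follow from \eqref{bern}.
\end{proof}

\section{Details of the bracket computations}

We use one property of the noise beyond its H\"older continuity. Extend $\xi$ to a two-sided Brownian motion. Let $\cW$ be the separable Banach space of continuous $f:\mR\to E$ with $f(0)=0$ and $f(\tau)=o(|\tau|)$ at infinity, with norm $\sup|f(\tau)|/(1+|\tau|)$.

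\begin{lemma}\label{rough}
Almost surely the following holds. For every rational $t_0$, each $f\in\cW$ is a limit point, as $\eps\to0$, of the paths
\[
\tau\mapsto\eps^{-1}\big(\xi(t_0+\eps^2\tau)-\xi(t_0)\big).
\]
\end{lemma}

\begin{proof}
The map $f\mapsto2f(\cdot/4)$ preserves Wiener measure on $\cW$. It is mixing, because the measure is Gaussian and the covariances between a path and its iterates tend to zero. Wiener measure has full support. Apply the ergodic theorem to a countable base of open sets.
\end{proof}

Assume from now on that $\xi$ has this property. For $V=(v,\Theta)$, define
\begin{equation}\label{B}
\begin{aligned}
\cB(U,\Xi,V)&=\int_D\varphi\cdot(u\cdot\nabla v+v\cdot\nabla u)+\chi(u\cdot\nabla\Theta+v\cdot\nabla\theta)\\
&=\int_D\varphi\cdot(\omega v^\perp+\Omega u^\perp)+\chi(u\cdot\nabla\Theta+v\cdot\nabla\theta),
\end{aligned}
\end{equation}
where $\omega=\curl u$ and $\Omega=\curl v$. The form is extended complex trilinearly. Up to sign, it pairs $\Xi$ with the double bracket of the drift with the constant fields $U$ and $V$.

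We shall evaluate this bracket on two boundary layers, and replace $\Xi$ by its leading part $\Xi^{(m)}=(\varphi^{(m)},\chi^{(m)})$ at the plate. There are three cases:
\[
\begin{array}{c|c|c|c}
m&\text{assumption on }I\times\mT&\varphi^{(m)}&\chi^{(m)}\\ \hline
1&\text{none}&0&\fa y\\
4&\fa=0&(\fb y,\ -\p_x\fb\,y^2/2)&\p_x\fb\,y^4/24\\
5&\fa=\fb=0&(\fc y^2/2,\ -\p_x\fc\,y^3/6)&\p_x\fc\,y^5/120
\end{array}
\]
Let $\cB^{(m)}_{n,k}(t)$ be the second integral in \eqref{B}, taken over $\mT\times(0,\infty)$, with $\Xi=\Xi^{(m)}(t)$ and
\begin{equation}\label{layers}
\begin{aligned}
\Theta&=e^{inx}G,& v&=\nabla^\perp(in\,e^{inx}H),&\Omega&=in\,e^{inx}H'',\\
\theta&=e^{ikx}\bar G,& u&=\nabla^\perp(ik\,e^{ikx}\bar H),&\omega&=ik\,e^{ikx}\bar H'' .
\end{aligned}
\end{equation}
Finally, put
\[
\cN=\Big\{n\in k_0\mZ:\ \int_\mT\fa(t,x)e^{inx}\dif x=0\text{ for all }t\in I\Big\}.
\]

\begin{proposition}\label{bracket}
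In each of the three cases, $\cB^{(m)}_{n,k}=0$ on $I$ for all $n\in\cN$ and $k\in\cZ_0$.
\end{proposition}

\begin{proof}
By continuity, it suffices to consider a rational $t_0\in I$. Put $\tau=(t-t_0)/\eps^2$. We write $O(\eps^{\beta-})$ for a quantity that is $O(\eps^{\beta-\delta})$ for every $\delta>0$.

\emph{Step 1: an identity.} Fix a non-zero $h\in C_c^\infty(1,2)$, and set
\[
V^\eps(t)=(v,\Theta)=\eps^{-4}\int h(\lambda)e^{i\lambda\tau}V_{n,\lambda/\eps^2}\dif\lambda .
\]
This solves the linear heat--Stokes system. For every $N$, it satisfies the bounds \eqref{Vb} multiplied by $C_N\eps^{-4}(1+|\tau|)^{-N}$. By \eqref{adj} and Green's formula,
\[
\frac{\rm d}{{\rm d}t}\int_D(\varphi\cdot v+\chi\Theta)=\int_\mT\fa\,\Theta|_{y=0}\dif x+\cB(U,\Xi,V^\eps).
\]
The boundary term vanishes because $n\in\cN$.

Take $\eta\in C_c^\infty(I)$ equal to $1$ near $t_0$. For the rest of the proof, replace $U^1$ by $\eta U^1$, $U$ by $U^0+\eta U^1$, and $\Xi$ by $\eta\Xi$. Away from $t_0$, the function $V^\eps$ is smaller than any power of $\eps$. Hence
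\[
\int_\mR\cB(U,\Xi,V^\eps)\dif\tau=O(\eps^N)\qquad\text{for every }N .
\]
Write $f=f_{\rm lo}+f_{\rm hi}$, where $f_{\rm lo}=\sum_{\eps'\ge4\eps}\Pi_{\eps'}f$. The time frequencies of $V^\eps$ lie in $(\eps^{-2},2\eps^{-2})$, so $\cB(U_{\rm lo},\Xi_{\rm lo},V^\eps)$ has zero integral. Therefore
\begin{equation}\label{three}
\int\Big(\cB(U_{\rm lo},\Xi_{\rm hi},V^\eps)+\cB(U^1_{\rm hi},\Xi,V^\eps)+\cB(U^0_{\rm hi},\Xi,V^\eps)\Big)\dif\tau=O(\eps^N).
\end{equation}
The main term will be of order $\eps^{m+1}$. In the estimates below we omit the integrable factor $(1+|\tau|)^{-N}$.

\emph{Step 2: the first two terms.} We have $|\hat u_{\rm lo}|+|\hn u_{\rm lo}|\lesssim y$ and $|\hn\theta_{\rm lo}|\lesssim1$. Also $|\hat v|+|\hn v|\lesssim\rho^{-1}$. The first form of \eqref{B} gives
\[
|\cB(U_{\rm lo},\Xi_{\rm hi},V^\eps)|\lesssim\int_D|\varphi_{\rm hi}|+|\chi_{\rm hi}|\big(\eps^{-3}e^{-cy/\eps}+\rho^{-1}\big).
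\]
By Proposition \ref{adjreg}, this is $O(\eps^{4-})$. If $\fa=0$, it is $O(\eps^{7-})$.

In the second term, integrate by parts to remove all derivatives from $U^1_{\rm hi}$. Suppose that $\chi$ and $\hn\chi$ are $O(y^l)$. Proposition \ref{state} gives
\[
|\cB(U^1_{\rm hi},\Xi,V^\eps)|\lesssim\eps^{7-\delta}\int_0^1\big(\rho^{-1}+\eps^{-4}y^le^{-cy/\eps}+y^l\rho^{-4}\big)\dif y .
\]
With $l=1$ this is $O(\eps^{5-})$. If $\fa=0$, we take $l=4$ and get $O(\eps^{7-})$. Thus both terms are $o(\eps^{m+1})$ in all three cases.

\emph{Step 3: localization of the third term.} Use the second form of \eqref{B}. By \eqref{U0}, $U^0_{\rm hi}$ satisfies \eqref{Vb} multiplied by $C_\delta\eps^{1-\delta}$. Note also that $|\varphi\cdot v^\perp|\le d|\hat\varphi||\hat v|$.

In the region $y>1/2$, only the vorticity layers at the upper plate are not exponentially small. Since $\hat\varphi=O(d)$, they contribute at most
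\[
C\eps^{4-\delta}\int_0^1(1-y)^2e^{-c(1-y)/\eps}\dif y=O(\eps^{7-}).
\]
Let $\cB'$ denote the integral over $y<1/2$. For any functions $\tilde\Xi=(\tilde\varphi,\tilde\chi)$, the same bounds give
\[
|\cB'(U^0_{\rm hi},\tilde\Xi,V^\eps)|\lesssim\eps^{-\delta}\int_{y<1/2}\big(|\tilde\chi|+\eps^2y|\tilde\varphi_1|+\eps^2|\tilde\varphi_2|\big)e^{-cy/\eps}.
\]
Apply this to $\tilde\Xi=\Xi(t)-\Xi^{(m)}(t_0)$. By Proposition \ref{adjreg}, the Taylor remainder gains at least one power of $\eps$ over $\eps^{m+1}$. Freezing the coefficient at $t_0$ gains $\eps^2|\tau|$. So the result is $O(\eps^{(m+2)-})$.

Now $\Xi^{(m)}(t_0)$ does not depend on time. We may therefore add back $U^0_{\rm lo}$, whose contribution is zero. From \eqref{three} we conclude that
\begin{equation}\label{small}
\eps^{-m-1}\int\cB'(U^0,\Xi^{(m)}(t_0),V^\eps)\dif\tau\longrightarrow0 .
\end{equation}

\emph{Step 4: the limit.} Put $z^\eps(\tau)=\eps^{-1}(z^\sharp(t_0+\eps^2\tau)-z(t_0))$. By the definition of $U^0$, the left-hand side of \eqref{small} equals
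\[
\sum_{k\in\cZ_0}\int z^\eps_k(\tau)\int h(\lambda)\beta_k^\eps(\lambda)e^{i\lambda\tau}\dif\lambda\dif\tau,
\]
where
\[
\beta^\eps_k(\lambda)=\eps^{-m-4}\,\cB'\big(V_{k,-\lambda/\eps^2},\Xi^{(m)}(t_0),V_{n,\lambda/\eps^2}\big).
\]
By \eqref{Vb}, the functions $\beta^\eps_k$ are holomorphic and uniformly bounded near $[1,2]$. Rescale $y$ by $\eps\lambda^{-1/2}$. Lemma \ref{resp} and dominated convergence give
\[
\beta_k^\eps(\lambda)\to\lambda^{-(m+4)/2}\cB^{(m)}_{n,k}(t_0).
\]
By Vitali's theorem, the convergence holds in $C^\infty[1,2]$. Hence the inner integrals converge in the Schwartz space, to $\cB^{(m)}_{n,k}(t_0)\,h_m(\tau)$. Here $h_m\neq0$ does not depend on $k$.

The increments of $z^\sharp$ and of $\xi$ from $t_0$ differ by $O(|t-t_0|)$. By Lemma \ref{rough}, every $f\in\cW$ is therefore a limit point of $z^\eps$. Thus
\[
\sum_{k\in\cZ_0}\cB^{(m)}_{n,k}(t_0)\int f_k(\tau)h_m(\tau)\dif\tau=0\qquad\text{for all }f\in\cW .
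\]
By linearity this extends to the complexification of $\cW$. Taking $f$ with a single Fourier mode $k$ finishes the proof.
\end{proof}

It remains to compute the coefficients. For the fields \eqref{layers},
\begin{equation}\label{thermal}
u\cdot\nabla\Theta+v\cdot\nabla\theta=e^{i(n+k)x}\big(-n^2H\bar G'-k^2\bar HG'+2nk\re(H'\bar G)\big).
\end{equation}
With $K=r^2/(r+1)$, the definition \eqref{prof} gives
\begin{equation}\label{laplace}
\mu\int_0^\infty H(y)e^{-\mu sy}\dif y=\frac K{s(s+1)(s+r)},\qquad\re(\mu s)>0 .
\end{equation}
The function $\bar G$ corresponds to $s=-i$.

\subsection{Covering the temperature direction}

\begin{lemma}\label{temp}
Assume Hypothesis \ref{hyp}. If $\cZ_0\subset\cN$, then $\fa=0$ on $I\times\mT$.
\end{lemma}

\begin{proof}
By \eqref{thermal},
\[
\cB^{(1)}_{n,k}=P(n,k)\int_\mT\fa\,e^{i(n+k)x}\dif x,\qquad P(n,k)=n^2A+k^2\bar A+2nk\re B,
\]
where $A=-\int_0^\infty yH\bar G'$ and $B=\int_0^\infty yH'\bar G$. Differentiating \eqref{laplace}, and also its product with $s$, we obtain
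\[
A=\frac K{\sqrt2\,(r-i)}\Big(\frac{1+3i}2+\frac1{r-i}\Big),\qquad
B=\frac K{\sqrt2\,(r-i)}\Big(\frac{1+i}2+\frac1{r-i}\Big).
\]
With $K'=K/(2\sqrt2(r^2+1)^2)$, it follows that
\begin{align*}
\im P(n,k)&=K'(n^2-k^2)\big((3r+1)(r^2+1)+4r\big),\\
P(k,k)&=4K'k^2(r^3+r-4).
\end{align*}
Proposition \ref{bracket} therefore gives
\[
n\in\cN,\quad k\in\cZ_0,\quad|n|\ne|k|\quad\Longrightarrow\quad n+k\in\cN .
\]
If $\nu\ne\nu_*$, it also gives $2k_0\in\cN$. So under Hypothesis \ref{hyp}, the set $\cN$ contains $jk_0$ for some $j\ge2$. Steps of $\pm k_0$ then give every $j\geq2$. Since $\cN$ is symmetric and contains $0$ and $k_0$, it equals $k_0\mZ$.
\end{proof}

\subsection{Covering the velocity direction}

\begin{lemma}\label{moment}
For every $\nu>0$, the numbers $M_m=\int_0^\infty y^mH\bar G\dif y$, $m=4,5$, are non-zero. Moreover
\begin{equation}\label{flame}
\im\int_0^\infty H'\bar H\dif y=-\frac{r^2}{2(r^2+1)} .
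\end{equation}
\end{lemma}

\begin{proof}
Differentiate \eqref{laplace} $m$ times at $s=-i$. Up to a non-zero factor, $M_m$ is the complete homogeneous symmetric polynomial of degree $m$ in $1$, $(1+i)^{-1}$ and $(1+ir)^{-1}$. Its product with $(1+ir)^m$ is
\[
Q_m=\sum_{l=0}^m(1+ir)^l\sum_{j=0}^l(1+i)^{-j}.
\]
Expanding, we find
\begin{align*}
4\re Q_4&=25+45r-45r^2-25r^3+4r^4,\\
4\im Q_4&=-16+49r+49r^2-21r^3-5r^4,\\
8\re Q_5&=57+135r-160r^2-140r^3+43r^4+9r^5,\\
8\im Q_5&=-41+133r+188r^2-112r^3-55r^4+7r^5 .
\end{align*}
A real zero of $Q_m$ would give a non-constant common factor in $\mZ[r]$ of the corresponding pair.

For $m=4$, the leading coefficient of this factor divides $4$, so it stays non-constant modulo $5$. But modulo $5$ the first polynomial is $4r^4$, and the second does not vanish at $0$.

For $m=5$, the leading coefficient divides $7$, so the factor stays non-constant modulo $3$. Modulo $3$ the first polynomial is $r^2(r^2+r-1)$, and $r^2+r-1$ is irreducible. The second polynomial has remainder $1$ modulo $r$, and remainder $2+2r$ modulo $r^2+r-1$. So there is no common factor in either case.

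Finally, use \eqref{prof} and the complex conjugate of \eqref{laplace} at $s=-i$ and $s=-ir$:
\[
\int_0^\infty H'\bar H=\frac K{(1-\nu)(1+i)}\Big(\frac1{r+i}-\frac1{r^2(1+ir)}\Big)=\frac{K\,(r^2+r+1-ir)}{(r+1)(r^2+1)(1+i)} .
\]
The imaginary part is \eqref{flame}.
\end{proof}

The quantity \eqref{flame} is, up to a factor, the integrated Reynolds stress of a travelling thermal wave. This stress drives the mean flow in the moving flame experiment \cite{St}.

\begin{lemma}\label{vel}
Assume Hypothesis \ref{hyp}. If $\fa=0$ on $I\times\mT$, then $\fb=\fc=0$ there.
\end{lemma}

\begin{proof}
Now $\cN=k_0\mZ$. For $k=0$ we have $u=0$ and $\omega=0$ in \eqref{layers}. So \eqref{thermal} gives
\[
\cB^{(4)}_{n,0}=\frac{n^2\bar\mu M_4}{24}\int_\mT\p_x\fb\,e^{inx}\dif x .
\]
By Proposition \ref{bracket} and Lemma \ref{moment}, $\p_x\fb=0$. Thus $\varphi^{(4)}=(\fb(t)y,0)$ and $\chi^{(4)}=0$. Taking $n=-k=k_0$, we get
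\[
\cB^{(4)}_{k_0,-k_0}=iLk_0^3\,\fb\int_0^\infty y(H''\bar H-\bar H''H)\dif y=2Lk_0^3\,\fb\,\im\int_0^\infty H'\bar H\dif y .
\]
By \eqref{flame}, $\fb=0$. The case $m=5$ of Proposition \ref{bracket} now applies, and
\[
\cB^{(5)}_{n,0}=\frac{n^2\bar\mu M_5}{120}\int_\mT\p_x\fc\,e^{inx}\dif x .
\]
Hence $\p_x\fc=0$. Finally, integrate the equation for $\varphi_1$ over $x$ and let $y\to0$. The pressure drops out, and $\p_t\varphi_1$ and $F_1$ vanish at the plate. So $\int_\mT\fc\dif x=0$, and therefore $\fc=0$.
\end{proof}

\section{Spectral properties of $\cM_T$}

\begin{thm}\label{mall}
Assume Hypothesis \ref{hyp}. For every $T>0$ and $X_0\in\cX$, the operator $\cM_T$ is almost surely injective.
\end{thm}

\subsection{Unique continuation}
We keep the setting of Section 3.

\begin{lemma}\label{uc}
If $\fa=\fb=\fc=0$ on $I\times\mT$, then $\Xi=0$ on $I\times D$.
\end{lemma}

\begin{proof}
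Fix $t_0\in I$ and $y_0<1$. Choose a smooth cut-off in $(t,y)$, with compact support in $I\times[0,1)$, that equals $1$ for $y\le y_0$ and $t$ near $t_0$. Put
\[
\ell=(2-y)^2-M(t-t_0)^2,\qquad\ell_0=(2-y_0)^2 .
\]
Take $M$ so large that $\ell\le\ell_0$ wherever the cut-off differs from $1$. Write $\|f\|_R=\|e^{R\ell}f\|_{L^2(I\times D)}$.

Let $f$ have compact support as above, with $f=\p_yf=0$ at $y=0$. We claim that, for large $R$,
\begin{equation}\label{carl}
\sum_{j=0}^2R^{3/2-j}\|\nabla^jf\|_R\lesssim\|(\p_t+\nu\Delta)f\|_R .
\end{equation}
Put $w=e^{R\ell}f$. The conjugated operator is $S+A$, where
\[
S=\nu\Delta+\nu R^2\ell_y^2-R\ell_t,\qquad A=\p_t-2\nu R\ell_y\p_y-2\nu R
\]
are symmetric and antisymmetric respectively. Computing their commutator gives
\[
\|(S+A)w\|^2\ge\|Sw\|^2+8\nu^2R\|\p_yw\|^2+8\nu^2R^3\|\ell_yw\|^2-2MR\|w\|^2 .
\]
Since $|\ell_y|\ge2$, this controls $R^{3/2}\|w\|$ and $\|Sw\|$, and hence $R^{-1/2}\|\Delta w\|$. Interpolation gives \eqref{carl}. The same proof works for $\p_t+\Delta$ and for $\Delta$.

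The functions $\varphi$, $\chi$ and $\zeta=\curl\varphi$ have zero Cauchy data at $y=0$. By Proposition \ref{adjreg}, their first time derivatives and second space derivatives are bounded. Multiply them by the cut-off and keep the same names. All commutators with the cut-off are bounded by a quantity of the form $\mathcal E=CR^Ce^{R\ell_0}$.

Apply \eqref{carl} to $\Delta\varphi=\nabla^\perp\zeta$, to the equation for $\chi$, and to \eqref{zeta}. Absorb the advection terms, and recall that $y\p_y\theta$ is bounded. We obtain
\begin{align*}
R^{3/2}\|\varphi\|_R+R^{1/2}\|\nabla\varphi\|_R&\lesssim\|\nabla\zeta\|_R+\mathcal E,\\
\sum_{j=0}^2R^{3/2-j}\|\nabla^j\chi\|_R&\lesssim\|\varphi\|_R+\mathcal E,\\
R^{1/2}\|\nabla\zeta\|_R&\lesssim\|\nabla\varphi\|_R+\|\nabla\chi\|_R+\|y^{-1}\p_x\chi\|_R+\mathcal E .
\end{align*}
By Hardy's inequality and the second line,
\[
\|y^{-1}\p_x\chi\|_R\lesssim\|\nabla^2\chi\|_R+R\|\nabla\chi\|_R\lesssim R^{1/2}\|\varphi\|_R+\mathcal E .
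\]
For large $R$, these inequalities give $\|\nabla\zeta\|_R\lesssim\mathcal E$, and then $\|\Xi\|_R\lesssim\mathcal E$. Letting $R\to\infty$, we see that $\Xi=0$ where $\ell>\ell_0$. This region contains $\{t=t_0,\ y<y_0\}$, and $t_0$ and $y_0$ were arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{mall}}
\begin{proof}
Almost every $\xi$ has the two properties used in Sections 3 and 4. Fix such a path. Let $(z_*,\Xi_*)\in\cX$ be orthogonal to the range of $\cA_T$, and solve \eqref{adj} with $\Xi(T)=\Xi_*$.

The variations in \eqref{dual} do not change $z(T)$. So $\fa(t,\cdot)$ is orthogonal to $E$ for $0<t<T$. In other words, $\cZ_0\subset\cN$ for every $I\Subset(0,T)$. Lemmas \ref{temp}, \ref{vel} and \ref{uc} give $\Xi=0$ on $(0,T)$. By continuity in $L^2$, we have $\Xi_*=0$. Since the noise can produce any variation of $z(T)$, also $z_*=0$.
\end{proof}

We now turn injectivity into a contraction estimate. It takes the place of the gradient bounds used in \cite{HM06,FGRT,PHZ}.

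\begin{proposition}\label{couple}
Let $T,\delta>0$, and let $\mathcal K\subset\cX$ be compact. There are $r_1,C>0$ with the following property. For $X\in\mathcal K$ and $\|X-X'\|\le r_1$, there exist two random paths $\xi,\xi'$, each of law $\mP$, and a partition of the probability space into events $G_0,G_1,G_2$, such that:
\begin{enumerate}
\item $\|S_T(X,\xi)-S_T(X',\xi')\|\le\delta\|X-X'\|$ on $G_0$;
\item $\xi=\xi'$ on $G_1$, and $G_1$ has probability at most $\delta$;
\item $G_2$ has probability at most $C\|X-X'\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By compactness, it suffices to treat $X$ in a neighbourhood of a fixed $X_0$. By Theorem \ref{mall}, there is a compact $\Gamma\subset\cW_T$, with $\mP(\Gamma)\ge1-\delta$, on which $\cA_T(X_0,\cdot)$ has dense range.

Let $\xi_0\in\Gamma$. Since $J_T$ is compact, there is a bounded finite-rank operator $R:\cX\to\cH$ with $\|J_T+\cA_TR\|<\delta$ at $(X_0,\xi_0)$. Since $S_T$ is $C^1$,
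\[
\|S_T(X+Y,\xi+RY)-S_T(X,\xi)\|\le\delta\|Y\|
\]
for $X$ near $X_0$, for $\xi$ in a ball about $\xi_0$, and for small $Y$.

Cover $\Gamma$ by finitely many such balls, with operators $R_1,\dots,R_N$, and put $R_0=0$. Choose Lipschitz functions $\pi_0,\dots,\pi_N\ge0$ on $\cW_T$ with sum $1$. We require that $\pi_0=0$ on $\Gamma$, and that $\pi_j$ vanish outside the $j$th ball for $j\geq1$.

Let $Y=X'-X$. Draw $\xi$, then draw $j$ with probability $\pi_j(\xi)$, and put $\tilde\xi=\xi+R_jY$. The law of $\tilde\xi$ has density
\[
\sum_j\pi_j(\cdot-R_jY)\,\mathcal D_{R_jY}
\]
with respect to $\mP$, where $\mathcal D_h$ is the Cameron--Martin density of the shift $h$. Since $\|\mathcal D_h-1\|_{L^1}\le\|h\|_\cH$, this law is within $C\|Y\|$ of $\mP$ in total variation. By maximal coupling, there is a path $\xi'$ of law $\mP$ such that $G_2=\{\xi'\ne\tilde\xi\}$ satisfies (3). Take $G_1=\{j=0\}\setminus G_2$ and $G_0=\{j\ge1\}\setminus G_2$.
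\end{proof}

\section{Proof of Theorem \ref{main}}

For a cost function $\varrho$, let $W_\varrho$ denote the infimum of its integral over all couplings of two measures.

\begin{proof}[Proof of Theorem \ref{main}]
(a) \emph{Lyapunov function and existence.} By \eqref{e2}, we can fix $T$ such that
\[
\|S_{2T}(X,\xi)\|^2\le\tfrac14\|X\|^2+C(1+\|\xi\|_{2T}^2).
\]
Put $P=P_{2T}$. By Lemma \ref{energy}, the Lipschitz constant of $S_{2T}(\cdot,\xi)$ on the unit ball about $X$ is at most
\[
\cL=\exp\big(C_1(1+\|X\|^2+\|\xi\|_{2T}^2)\big).
\]
Let $\cV(X)=e^{\alpha\|X\|^2}$ and $p=\alpha/(4C_1)$. For all small $\alpha>0$ we have $p\le1$, and Fernique's theorem gives
\begin{equation}\label{lyap}
\Big(\mE\big[\cL^{2p}\,\cV(S_{2T}(X,\xi))^2\big]\Big)^{1/2}\le C_2\cV(X)^{1/2}.
\end{equation}
In particular $P\cV\le\frac12\cV+\frac12C_2^2$. Hence $P^N\cV\le\frac12\cV+C_2^2$ for all $N\geq1$, and every invariant probability measure integrates $\cV$. Together with \eqref{e2}, this also gives
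\begin{equation}\label{unif}
\sup_{t\ge0}P_t\cV(X)\le Ce^{C_3\alpha\|X\|^2},
\end{equation}
with $C_3$ independent of $\alpha$. By \eqref{unif} and Lemma \ref{energy}(3), the laws of $X_t$, $t\ge1$, are tight. The semigroup is Feller, so the Krylov--Bogoliubov argument provides an invariant measure $\mu_*$.

(b) \emph{Contraction of small distances.} We claim that there are $r_0\in(0,1)$ and $C$ with the following property. For $\|X-X'\|\le r_0$, there are a coupling $(Y,Y')$ of $P(X,\cdot)$ and $P(X',\cdot)$, and an event $G$ of probability at most $C\|X-X'\|$, such that
\begin{equation}\label{contr}
\mE\big[\mathbf 1_{G^c}\|Y-Y'\|^p\,\cV(Y)\big]\le\tfrac12\|X-X'\|^p\,\cV(X).
\end{equation}
If $\cV(X)\ge4C_2^2$, use the same noise for both solutions and apply \eqref{lyap}.

Otherwise $X$ lies in a fixed ball. Use the same noise on $[0,T]$, and let $\delta>0$. By Lemma \ref{energy}, there are a compact set $\mathcal K$ and a number $M\ge1$ such that, with probability at least $1-\delta$,
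\[
X_T\in\mathcal K\qquad\text{and}\qquad\|X_T-X'_T\|\le M\|X-X'\| .
\]
On this event, continue on $[T,2T]$ with the coupling of Proposition \ref{couple} for the parameter $\delta/M$, and let $G$ be its event $G_2$. This is possible if $Mr_0\le r_1$. Off this event, continue with the same noise.

On $G^c$ there are two possibilities. Either $\|Y-Y'\|\le\delta\|X-X'\|$, or we are in an event of probability at most $2\delta$ on which the noises agree throughout. In the second case $\|Y-Y'\|\le\cL\|X-X'\|$. By \eqref{lyap}, the left-hand side of \eqref{contr} is at most
\[
C_2\big(\delta^p+\sqrt{2\delta}\big)\|X-X'\|^p\,\cV(X).
\]
A small $\delta$ proves the claim.

Decrease $r_0$ so that $Cr_0\le\frac14$, and define
\[
\varrho(X,X')=\min\Big\{1,\ r_0^{-p}\|X-X'\|^p\min\{\cV(X),\cV(X')\}\Big\}.
\]
If $\varrho(X,X')<1$, then $\|X-X'\|\le r_0\varrho(X,X')$. Label the points so that $\cV(X)\le\cV(X')$. Then \eqref{contr} gives
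\[
W_\varrho(P(X,\cdot),P(X',\cdot))\le\tfrac34\varrho(X,X').
\]
Since $\varrho\le1$, the kernel $P$ never increases $W_\varrho$. So the same bound holds for every $P^N$.

(c) \emph{Irreducibility.} Let $B$ be a ball about $0\in\cX$ so small that $\varrho\le\frac12$ on $B\times B$. Suppose that $\cV(X_0)\le8C_2^2$. By \eqref{e1}, there are $N$ and $\delta>0$, independent of $X_0$, such that $X_{2NT}\in B$ whenever
\[
|z(t)-(1-t)_+z(0)|<\delta\qquad\text{for }0\le t\le2NT .
\]
This event has positive probability, because $\xi$ is non-degenerate in $E$. Its probability is lower semicontinuous in $z(0)$, which ranges over a compact set. Hence $P^N(X_0,B)\ge q$ for some fixed $q>0$.

(d) \emph{Mixing.} Put $\Sigma=\cV(X)+\cV(X')$ and $\tilde\varrho=(\varrho\,(1+\beta\Sigma))^{1/2}$. By the Cauchy--Schwarz inequality,
\[
W_{\tilde\varrho}\big(P^N(X,\cdot),P^N(X',\cdot)\big)^2\le W_\varrho\big(P^N(X,\cdot),P^N(X',\cdot)\big)\,\big(1+\tfrac12\beta\Sigma+2\beta C_2^2\big).
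\]
If $\Sigma\ge8C_2^2$, the right-hand side is at most
\[
\frac{1+6\beta C_2^2}{1+8\beta C_2^2}\,\tilde\varrho^{\,2}.
\]
If $\Sigma<8C_2^2$, we use (b) when $\varrho<1$, and (c) with independent noises when $\varrho=1$. The right-hand side is then at most
\[
\max\{\tfrac34,\,1-\tfrac12q^2\}\,(1+2\beta C_2^2)\,\tilde\varrho^{\,2}.
\]
For small $\beta$, it follows that $P^N$ is a strict contraction for $W_{\tilde\varrho}$. Invariant measures integrate $\cV$, so $\mu_*$ is unique. Moreover,
\[
W_{\tilde\varrho}(P^{jN}(X,\cdot),\mu_*)\le Ce^{-cj}\cV(X).
\]
Since $\cV^{1/2}$ grows faster than any polynomial, $|\Phi(X)-\Phi(X')|\le C_m[\Phi]_m\,\tilde\varrho(X,X')$. Write $t=2NTj+s$ with $0\le s<2NT$, and use the Markov property and \eqref{unif}. Choosing $\alpha$ with $C_3\alpha\le\eta$, we obtain (i).

(e) \emph{Law of large numbers.} Subtract a constant so that $\int\Phi\dif\mu_*=0$. Fix an $\alpha$ for which \eqref{unif} holds, and apply (i) with $\eta=\alpha/2$. For $s\le t$, the Markov property gives
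\[
\big|\mE[\Phi(X_s)\Phi(X_t)]\big|\le Ce^{-\gamma_0(t-s)}\,\mE\big[|\Phi(X_s)|e^{\eta\|X_s\|^2}\big]\le C(X_0,\Phi)\,e^{-\gamma_0(t-s)} .
\]
Hence the mean square of the time average over $[0,T]$ is $O(1/T)$. This proves (ii).
\end{proof}

\end{document}
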